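\documentclass[11pt,a4paper]{amsart}

\usepackage{amsmath, amsthm, amssymb}

\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\bif}{\mathrm{bif}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claim}{Claim}
\newtheorem{mainth}{Theorem}

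\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{fact}[theorem]{Fact}

\begin{document}

\title[Kodaira dimension of dynamical moduli spaces]{Kodaira dimension of
moduli spaces of endomorphisms having many marked preperiodic points and
the bifurcation current}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that for every $N\ge 1$ and every $d>1$, the moduli space of
endomorphisms of $\bP^N$ of degree $d$ with a marked point of period $n$ is
of general type when $n$ is large. This was conjectured by Silverman. The same
holds for every large preperiodic portrait. For rational functions on $\bP^1$,
all positive dimensional subvarieties of these spaces are of general type as
well, and in particular so are the loci $\Per_c^*(n)$ on which a marked critical
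point has exact period $n$. The proof transfers the positivity of the
bifurcation current to the canonical class by means of a differential equation
for preperiodic points.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The parameter space of a family of rational functions contains many
subvarieties cut out by dynamical conditions. A basic example is the
hypersurface $\Per_c^*(n)$ on which a marked critical point $c$ has exact period
$n$. Pluripotential theory describes where these hypersurfaces lie: they
equidistribute towards the activity current of $c$, and their sums over the
critical points equidistribute towards the bifurcation current
(Dujardin--Favre \cite{DF}, Okuyama \cite{Okuyama}). Much less is known about
what they are as algebraic varieties, once their dimension exceeds one. The same
is true of the moduli spaces of maps with a marked periodic point, which are the
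dynamical analogues of modular varieties with level structure. Silverman
\cite{SilvermanICM} conjectured that the latter are of general type when the
period is large. The purpose of this article is to prove this conjecture in every
dimension and every degree, and to extend it to subvarieties. For the
background, see the survey \cite{Trends}.

\subsection{Positivity of the canonical class $K_X$}

Fix integers $N\ge 1$ and $d>1$. Let $\End=\End_d^N$ be the variety of
endomorphisms of $\bP^N$ of algebraic degree $d$. Its quotient
$\cM=\cM_d^N$ by $\PGL_{N+1}$-conjugation is a geometric quotient and an affine
variety over $\bQ$ (see \cite{Levy}). We write $[f]$ for the class of $f$, and
fix a closed embedding $\sigma:\cM\to\bA^r\subset\bP^r$. When $N=1$, let
$\cL\subset\cM$ be the locus of flexible Latt\`es maps, which is a curve if $d$
is a square and is empty otherwise (see \cite{MilnorLattes}).

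Our reference for positivity of divisors is \cite{Lazarsfeld}. An irreducible
complex variety is of {\itshape general type} if the canonical class of a smooth
projective model of it is big.

\begin{definition}[an algebraic family of maximal variation]\label{th:family}
Let $X$ be a smooth irreducible complex projective variety of positive
dimension. An {\itshape algebraic family} over $X$ is an endomorphism $f$ of
$\bP^N$ of degree $d$ defined over the function field $\bC(X)$. We always
assume, as we may after blowing up $X$, that the rational map
$\sigma_f:=\sigma([f]):X\to\bP^r$ is a morphism, and we set
\begin{gather*}
 A_f:=\sigma_f^*\cO(1).
\end{gather*}
The family has {\itshape maximal variation} if $\sigma_f$ is generically finite
onto its image, that is, if $A_f$ is big. It {\itshape lies in} a closed subset
$Z$ of $\cM$ if $[f]\in Z(\bC(X))$. A {\itshape marked preperiodic point} is a
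point of $\bP^N(\bC(X))$ whose orbit under $f$ is finite.
\end{definition}

Our main theorem says that marking many preperiodic points forces the canonical
class of the parameter space to be large.

\begin{mainth}\label{th:main}
For every $N\ge 1$, $d>1$, and $\beta>0$, there are $n_0\in\bN$ and a Zariski
closed subset $Z\subsetneq\cM_d^N$ with the following property. If an algebraic
family $f$ over $X$ has maximal variation, does not lie in $Z$, and has at least
$n_0$ marked preperiodic points, then
\begin{gather}
 K_X-\beta A_f\quad\text{is pseudoeffective},\label{eq:main}
\end{gather}
and in particular $X$ is of general type.

When $N=1$, we can take $Z=\cL$, and $X$ is of general type even if $f$ lies
in $\cL$.
\end{mainth}

\begin{remark}\label{th:exception}
For $N\ge 2$, an exceptional set is necessary. The family
$(z_1^d+\lambda,z_2^d,\ldots,z_N^d)$ over the $\lambda$-line has maximal
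variation, and has infinitely many constant preperiodic points in the hyperplane
at infinity. Our proof uses a compactness argument, and gives no explicit value
of $n_0$.
\end{remark}

The idea of the proof is that when a point crosses a critical value of $f^m$,
one of its preimages moves with infinite speed. The positivity of the
bifurcation current says that the critical values of $f^m$ move a lot, whereas
the poles of the velocity of a marked point are bounded in terms of $K_X$. If
\eqref{eq:main} fails, these two facts force all the marked preperiodic points
to satisfy one differential equation of first order and bounded degree. We then
show that such an equation cannot hold on a large invariant set.

\subsection{The varieties $\cM_d^N[\cP]$ and $\Per_c^*(n)$}

\begin{definition}[{Doyle--Silverman \cite{DS}}]
A {\itshape preperiodic portrait} is a finite set $\cP$ with a self-map $\tau$.
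Let $\End[\cP]$ be the variety of tuples $(f,(z_i)_{i\in\cP})$, where $f\in\End$
and the $z_i$ are distinct points of $\bP^N$ satisfying $f(z_i)=z_{\tau(i)}$.
The moduli space $\cM[\cP]=\cM_d^N[\cP]$ is the geometric quotient of
$\End[\cP]$ by $\PGL_{N+1}$.
\end{definition}

Silverman's conjecture is the case of the first assertion below in which $\cP$
is a single cycle.

\begin{mainth}\label{th:moduli}
For every $N\ge 1$ and $d>1$, there are $n_0\in\bN$ and a Zariski closed subset
$Z\subsetneq\cM_d^N$ such that the following hold for every preperiodic portrait
$\cP$ with $\#\cP\ge n_0$.
\begin{enumerate}
 \item Every irreducible component of $\cM_d^N[\cP]$ is of general type.
 \item Every irreducible subvariety of $\cM_d^N[\cP]$ of positive dimension
 whose image in $\cM_d^N$ is not contained in $Z$ is of general type.
 \item If $N=1$, then every irreducible subvariety of $\cM_d^1[\cP]$ of positive
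 dimension is of general type.
\end{enumerate}
\end{mainth}

Blanc--Canci--Elkies \cite{BCE} showed that the moduli surface of quadratic
rational functions with a point of period $n$ is rational for $n\le 5$ and of
general type for $n=6$. To our knowledge, the conjecture was open for every pair
$(N,d)$. For curves, much more is known: see Morton \cite{Morton} and
Doyle--Poonen \cite{DP} for the genus and the gonality of dynatomic curves,
Bonifant--Kiwi--Milnor \cite{BKM} for cubic polynomials with a periodic critical
point, and Ji--Xie \cite{JX} for the relation between genus, gonality, and
bifurcation. The third assertion is a dynamical analogue of the theorems of
Brunebarbe \cite{Brunebarbe} and Abramovich--V\'arilly-Alvarado \cite{AVA} on
moduli spaces of abelian varieties with a full level structure.

We state two consequences for rational functions.

\begin{corollary}\label{th:superattracting}
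For every $d>1$, there is $n_0\in\bN$ with the following property. Let $\Lambda$
be a complex quasiprojective variety, let $f:\Lambda\to\End_d^1$ be a morphism
such that $\lambda\mapsto[f_\lambda]$ has finite fibers, and let
$c:\Lambda\to\bP^1$ be an algebraic marked critical point. Then for every
$n\ge n_0$, all the positive dimensional irreducible subvarieties of
\begin{gather*}
 \Per_c^*(n):=\{\lambda\in\Lambda:c(\lambda)\text{ has exact period }n
 \text{ under }f_\lambda\}
\end{gather*}
are of general type.
\end{corollary}

The Bombieri--Lang conjecture predicts that the rational points of a positive
dimensional variety of general type over a number field are not Zariski dense.

\begin{corollary}\label{th:Lang}
Assume the Bombieri--Lang conjecture. For every $d>1$, there is $n_0\in\bN$ such
that the following hold over every number field $k$.
\begin{enumerate}
 \item For each $n\ge n_0$, only finitely many $\PGL_2(k)$-conjugacy classes of
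 $f\in k(z)$ of degree $d$ have a point of exact period $n$ in $\bP^1(k)$.
 \item For each $\ell\in\bN$, the number of preperiodic points in $\bP^1(k)$ of
 eventual period at most $\ell$ is bounded uniformly over all $f\in k(z)$ of
 degree $d$.
\end{enumerate}
\end{corollary}

\begin{remark}
We rely on the non-vanishing of bifurcation measures, due to
Gauthier--Okuyama--Vigny and Gauthier--Taflin--Vigny (Fact \ref{th:measure}),
and on a theorem of Fakhruddin about generic endomorphisms (Fact
\ref{th:Fakhruddin}). Studying points over a function field together with their
derivatives is a method going back to Manin and developed by Buium \cite{Buium}.
Lemma \ref{th:hypersurface} is an elementary case of Zhang's inequality
\cite{Zhang}. The passage from a positive volume to a height inequality in Lemma
\ref{th:height} follows the method of Yuan--Zhang \cite{YZ} and of \cite{GTV};
for $N=1$, the comparison of critical and moduli heights is due to Ingram
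\cite{Ingram}. For heights attached to movable curve classes, compare
\cite{GVF}.
\end{remark}

\subsection{Organization of this article}
Section \ref{sec:reduction} translates the failure of \eqref{eq:main} into the
existence of a derivation of small height. Section \ref{sec:equation} constructs
a differential equation for preperiodic points when the postcritical divisors
have large height, and Section \ref{sec:bifurcation} obtains this largeness from
the bifurcation current. Section \ref{sec:invariant} shows that a differential
equation on a dense invariant set exists only for a trivial deformation. Theorem
\ref{th:main} is proved in Section \ref{sec:proof}, and Theorem \ref{th:moduli}
and the corollaries in Section \ref{sec:moduli}.

\section{A reduction of Theorem \ref{th:main}}\label{sec:reduction}

\begin{notation}\label{th:notation}
Let $X$ be a smooth irreducible complex projective variety and set $K=\bC(X)$.
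We call a numerical curve class $\alpha\in N_1(X)_{\bR}$ {\itshape movable} if
$E\cdot\alpha\ge 0$ for every prime divisor $E$ on $X$. Such a class defines
(possibly trivial) non-archimedean absolute values
\begin{gather*}
 |t|_E:=\exp(-(E\cdot\alpha)\ord_Et)\quad\text{for }t\in K^*.
\end{gather*}
They are trivial on $\bC$ and satisfy the product formula $\prod_E|t|_E=1$. For
a non-zero vector $x=(x_i)$ over $K$, set
\begin{gather*}
 \|x\|_E:=\max_i|x_i|_E\quad\text{and}\quad h(x):=\sum_E\log\|x\|_E\ge 0.
\end{gather*}
The {\itshape height} $h(x)$ depends only on the projective point defined by
$x$. If this point is viewed as a rational map on $X$, which is regular in
codimension one, then $h(x)=x^*\cO(1)\cdot\alpha$. The height of a polynomial, a
matrix, or an endomorphism is that of its vector of coefficients. Omitting some
entries of a vector does not increase its height, and Gauss's lemma gives
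\begin{gather}
 h(PQ)=h(P)+h(Q)\label{eq:Gauss}
\end{gather}
for non-zero polynomials $P,Q$.

A finite extension of $K$ has the form $\bC(X')$, where $X'$ is smooth and
projective and $p:X'\to X$ is a generically finite morphism. We equip it with the
movable class $p^*\alpha/\deg p$. This does not change the heights of vectors
over $K$.
\end{notation}

Let $f$ be an algebraic family over $X$, and let $F=(F_0,\ldots,F_N)$ be a
homogeneous polynomial lift of $f$ over $K$. The {\itshape moduli height} of $f$
is
\begin{gather*}
 h_{\cM}(f):=h(\sigma_f)=A_f\cdot\alpha.
\end{gather*}

\begin{lemma}\label{th:derivation}
Suppose that $f$ has maximal variation and that \eqref{eq:main} fails. Then there
are a movable class $\alpha$ with $h_{\cM}(f)>0$, a non-zero $\bC$-derivation
$\partial$ of $K$, and numbers $b_E\ge 0$ such that
\begin{gather}
 |\partial t|_E\le e^{b_E}\max\{1,|t|_E\}^2
 \quad\text{for all }t\in K\text{ and all }E,\quad\text{and}
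 \label{eq:derivation}\\
 b:=\sum_Eb_E\le(\beta+\dim\cM+1)\,h_{\cM}(f).\label{eq:small}
\end{gather}
\end{lemma}

\begin{proof}
The pseudoeffective cone is closed and convex, so there is a movable $\alpha$
such that $K_X\cdot\alpha<\beta A_f\cdot\alpha$. Since $\alpha\neq 0$ and $A_f$
is in the interior of that cone, we have $A_f\cdot\alpha>0$.

Set $q=\dim X\le\dim\cM$. Composing $\sigma_f$ with a general linear projection,
we get a generically finite morphism $\pi:X\to\bP^q$ with $\pi^*\cO(1)=A_f$. The
divisor $B$ of its Jacobian is linearly equivalent to $K_X+(q+1)A_f$. Lift a
non-zero holomorphic vector field on $\bP^q$ to a rational vector field
$\partial$ on $X$. By Cramer's rule, the poles of $\partial$ are bounded by $B$.
Set $b_E:=(E\cdot\alpha)\ord_EB$. Then \eqref{eq:derivation} holds if $t$ is
regular along $E$, and otherwise follows from $\partial t=-t^2\partial(1/t)$.
Finally $b=B\cdot\alpha$, which gives \eqref{eq:small}.
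\end{proof}

We also need the usual bound for the heights of preperiodic points. The resultant
$\Res F$ has degree $\rho:=(N+1)d^N$ in the coefficients of $F$. For large $e$,
each $x_i^e\Res F$ is a combination of $F_0,\ldots,F_N$ whose coefficients are
universal forms in $x$, of degree $\rho-1$ in the coefficients of $F$. Hence
\begin{gather*}
 \|F(x)\|_E\ge|\Res F|_E\,\|F\|_E^{1-\rho}\,\|x\|_E^d,
\end{gather*}
and $h(f(z))\ge d\,h(z)-\rho\,h(f)$ for $z\in\bP^N(K)$. Applying this to a point
of maximal height in a finite orbit, we obtain
\begin{gather}
 h(z)\le\rho\,h(f)\quad\text{for every preperiodic }z\in\bP^N(K).
 \label{eq:preperiodic}
\end{gather}

\section{A differential equation for preperiodic points}\label{sec:equation}

\begin{definition}[the postcritical forms $\Delta_j$]\label{th:postcritical}
Let $F$ be a lift of an endomorphism $f$ over a field of characteristic $0$, and
set $J_F:=\det DF$. The iterate $G=F^m$ is a finite flat self-map of $\bA^{N+1}$
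of degree $d^{m(N+1)}$. The {\itshape norm} of a polynomial $P(x)$, which may also
depend on further variables, is the polynomial
\begin{gather*}
 (\Nm_GP)(\tilde y):=\prod_{G(x)=\tilde y}P(x),
\end{gather*}
where the roots $x$ are counted with multiplicities. The norm is multiplicative,
and sends a form of degree $\delta$ in $x$ to a form of degree $\delta d^{mN}$ in
$\tilde y$. For $j\in\bN$, set
\begin{gather*}
 \Delta_j(F):=\Nm_{F^j}J_F.
\end{gather*}
This is a non-zero form of degree $(N+1)(d-1)d^{jN}$, whose zero set is the image
under $f^j$ of the critical locus of $f$.
\end{definition}

In the rest of this section, $K$ and $\alpha$ are as in Notation
\ref{th:notation} and $f$ is defined over $K$. Set
\begin{gather}
 \eta_m(f):=\sum_{j=1}^m\frac{h(\Delta_j(F))}{d^{j(N+1)}},\label{eq:eta}
\end{gather}
which does not depend on the lift $F$. For $G=F^m$, the chain rule gives
$\Nm_GJ_G=\prod_{j=1}^m\Delta_j(F)^{d^{(m-j)(N+1)}}$, so that by
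\eqref{eq:Gauss},
\begin{gather}
 h(\Nm_GJ_G)=d^{m(N+1)}\eta_m(f).\label{eq:branch}
\end{gather}

We identify a point $z$ of an affine space with the projective point $(1:z)$,
and its height is understood accordingly.

\begin{lemma}[points of small height on a hypersurface]\label{th:hypersurface}
Let $\Phi$ be a polynomial over $K$ of degree $\delta\ge 1$ in $M$ variables, and
let $\Sigma\subset K^M$ be a set of zeros of $\Phi$ of height at most $H$, where
$H\ge0$. If $h(\Phi)>2^{M+1}\delta H$, then some polynomial of degree at most
$2\delta$ vanishes on $\Sigma$ and is not divisible by $\Phi$.
\end{lemma}

\begin{proof}
Let $\Pi_k$ be the space of polynomials of degree at most $k$, with its basis of
monomials. Set $W:=\Phi\cdot\Pi_\delta\subset\Pi_{2\delta}$ and $s:=\dim W$. The
annihilator $W^\perp$ has dimension $s'\le\dim\Pi_{2\delta}\le 2^Ms$. Define the
height of a subspace by its Pl\"ucker coordinates. Those of $W$ and $W^\perp$
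agree up to order and signs, so $h(W)=h(W^\perp)$.

Fix $E$ and scale $\Phi$ so that $\|\Phi\|_E=1$. Over the residue field,
multiplication by the reduction of $\Phi$ is injective. Hence the largest maximal
minor of the multiplication map $\Pi_\delta\to\Pi_{2\delta}$ has absolute value
$1$. Undoing the scaling and summing over $E$, we get $h(W)=s\,h(\Phi)$.

If the conclusion fails, then $W^\perp$ has a basis consisting of evaluations at
$s'$ points of $\Sigma$. Each of these has height at most $2\delta H$. Therefore
$s\,h(\Phi)\le 2\delta Hs'\le 2^{M+1}\delta Hs$, contrary to the hypothesis.
\end{proof}

The next lemma is the main step of the article.

\begin{lemma}\label{th:equation}
Let $\partial$ be a $\bC$-derivation of $K$ satisfying \eqref{eq:derivation} with
$b_E\ge 0$, and set $b=\sum_Eb_E$. Suppose that for some $m\in\bN$,
\begin{gather}
 \eta_m(f)>4^{N+1}(N+2)\bigl(b+4\rho\,h(f)\bigr).\label{eq:large}
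\end{gather}
Then there is a non-zero $R\in K[z_1,\ldots,z_N,w_1,\ldots,w_N]$, whose degree is
bounded in terms of $N,d,m$ only, such that
\begin{gather*}
 R(z,\partial z)=0\quad\text{for every preperiodic point }z\in K^N\text{ of }f.
\end{gather*}
\end{lemma}

\begin{proof}
Set $g=f^m$ and $G=F^m$. A complex linear change of the homogeneous coordinates
commutes with $\partial$ and preserves heights. It acts on the pairs
$(z,\partial z)$ by a birational map of degree at most two, and the points which
it sends to infinity can be taken care of by one more linear factor in $R$. So we
may assume that the hyperplane $\{x_0=0\}$ is contained neither in the critical
locus of $g$ nor in the image of that locus under $g$.

Let $C$ be an irreducible component, over $\overline K$, of the critical locus of
$g$. At a general point of $C$, the finite map $g$ reads
$(s_1,\ldots,s_N)\mapsto(s_1^e,s_2,\ldots,s_N)$ in suitable formal coordinates,
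where $e-1=\ord_CJ_G$. So $(Dg)^{-1}$ has a pole of order $e-1$ along $C$, and
the image of its leading term is the line $\ker Dg$. Choose a linear form $\ell$
on $\bC^N$ which, for every $C$, does not vanish identically on these lines.
Then
\begin{gather}
 \ell\circ(Dg)^{-1}\text{ has a pole of order }\ord_CJ_G\text{ along every }C.
 \label{eq:pole}
\end{gather}

Let $g^\partial$ and $G^\partial$ be the results of applying $\partial$ to $g$
and $G$, treating the variables as constants. Then
$\partial(g(z))=Dg(z)\,\partial z+g^\partial(z)$ whenever $z,g(z)\in K^N$. Define
a rational map $\Psi$ from $\bA^{2N}$ to $\bA^{2N+1}$ by
\begin{gather*}
 \Psi(z,w):=\bigl(g(z),\ Dg(z)w+g^\partial(z),\ \ell(w)\bigr)=:(y,w',u).
\end{gather*}

\begin{claim}
The closure of the image of $\Psi$ is a hypersurface, defined by an absolutely
irreducible $\Phi\in K[y,w',u]$ which satisfies
\begin{gather*}
 \deg\Phi\le(N+2)d^{m(N+1)}\quad\text{and}\quad
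 \frac{h(\Phi)}{\deg\Phi}\ge\frac{\eta_m(f)}{N+2}.
\end{gather*}
\end{claim}

\begin{proof}
Solving for $w$, we get
\begin{gather*}
 u=\ell\bigl(Dg(z)^{-1}(w'-g^\partial(z))\bigr)=\frac{P(x,w')}{Q(x)}.
\end{gather*}
Here $z_i=x_i/x_0$, the polynomial $P$ has degree one in $w'$, and $Q$ and the
coefficients of $P$ are forms in $x$ of the same degree $\delta$ without a common
factor. By \eqref{eq:pole}, $J_G$ divides $Q$. On the other hand, we have
$w_i=(x_0\xi_i-x_i\xi_0)/x_0^2$, where
\begin{gather*}
 \xi:=DG(x)^{-1}\bigl(G_0(x)\cdot(0,w')-G^\partial(x)\bigr).
\end{gather*}
Hence $Q$ divides $x_0^2J_G$, and $\delta\le(N+1)(d^m-1)+2\le(N+1)d^m$.

The polynomial $\Theta:=Q(x)u-P(x,w')$ has degree one in $(w',u)$ with coprime
coefficients, so it is absolutely irreducible. The zero set of $\Nm_G\Theta$ is
the image of $\{\Theta=0\}$ under $(x,w',u)\mapsto(G(x),w',u)$, and is thus also
absolutely irreducible. Setting $\tilde y=(1,y)$, we can write
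$\Nm_G\Theta=a\Phi^k$, where $a\in K^*$, $k\in\bN$, and $\Phi$ is an absolutely
irreducible equation of the closure of the image of $\Psi$. Since $\Nm_G\Theta$
is homogeneous in $\tilde y$, this substitution does not change its list of
coefficients.

Now $\Nm_G\Theta$ has degree $\delta d^{mN}$ in $\tilde y$ and degree
$d^{m(N+1)}$ in $(w',u)$. Hence
\begin{gather*}
 k\deg\Phi\le(N+2)d^{m(N+1)}.
\end{gather*}
The coefficient of the highest power of $u$ in $\Nm_G\Theta$ is $\Nm_GQ$, which
is divisible by $\Nm_GJ_G$. By \eqref{eq:Gauss} and \eqref{eq:branch},
\begin{gather*}
 k\,h(\Phi)=h(\Nm_G\Theta)\ge h(\Nm_GQ)\ge h(\Nm_GJ_G)=d^{m(N+1)}\eta_m(f).
\end{gather*}
These two inequalities prove the claim.
\end{proof}

Let $z\in K^N$ be a preperiodic point with $G_0(1,z)\neq 0$. Then $y=g(z)$ is
also preperiodic, and $\Psi(z,\partial z)=(y,\partial y,\ell(\partial z))$ is a
zero of $\Phi$. By \eqref{eq:derivation},
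\begin{gather*}
 \|(1,y,\partial y,\ell(\partial z))\|_E\le e^{b_E}\|(1,y)\|_E^2\|(1,z)\|_E^2
 \quad\text{for every }E,
\end{gather*}
so by \eqref{eq:preperiodic} this zero has height at most $H:=b+4\rho\,h(f)$. By
\eqref{eq:large} and the claim, Lemma \ref{th:hypersurface} applies with
$M=2N+1$. It gives a polynomial $R'$ of degree at most $2(N+2)d^{m(N+1)}$ which
vanishes at all these points and is not divisible by $\Phi$. Thus
$R'\circ\Psi\neq 0$. The denominators of $\Psi$ divide $G_0(1,z)^2$, so
\begin{gather*}
 R:=G_0(1,z)^{2\deg R'+1}\cdot(R'\circ\Psi)
\end{gather*}
is a polynomial with the required properties.
\end{proof}

\section{On $\Delta_j$, $\eta_m$, and the bifurcation current}
\label{sec:bifurcation}

\subsection{Fundamental facts}
For $f\in\End(\bC)$, let $L(f)$ be the sum of the Lyapunov exponents of its
measure of maximal entropy. We normalize $\rd\rd^c$ so that $\rd\rd^c\log|P|$ is
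the current of integration over the divisor of $P$.

\begin{fact}[{see \cite{BB}, and \cite{DeMarco} for $N=1$}]\label{th:Lyapunov}
The function $L$ is continuous and plurisubharmonic on $\End(\bC)$. For a lift
$F$ of $f$, the functions $g_{F,j}:=d^{-j}\log^+\|F^j\|_\infty$ converge to a
function $g_F$, uniformly on $\bC^{N+1}$ and locally uniformly in $F$, and
\begin{gather*}
 L(f)+\log d=\int_{\bC^{N+1}}\log|J_F|\,(\rd\rd^cg_F)^{N+1}.
\end{gather*}
The current $T_{\bif}:=\rd\rd^cL$ is the {\itshape bifurcation current}.
\end{fact}

\begin{definition}
An irreducible closed subvariety $Y$ of $\cM$ is {\itshape admissible} if either
$N\ge 2$ and $Y=\cM$, or $N=1$, $\dim Y>0$, and $Y\not\subset\cL$.
\end{definition}

\begin{fact}[non-vanishing of the bifurcation measure]\label{th:measure}
Let $Y$ be admissible, and let $V\subset\End$ be a smooth irreducible locally
closed subvariety whose projection to $\cM$ is a dominant and generically finite
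map to $Y$. Then
\begin{gather*}
 (T_{\bif}|V)^{\dim V}\neq 0.
\end{gather*}
This is due to Gauthier--Okuyama--Vigny \cite[\S 6]{GOV} for $N=1$ and to
Gauthier--Taflin--Vigny \cite{GTV} for $N\ge 2$. The statement does not depend on
the choice of $V$, since $L$ is continuous and conjugation invariant and so the
measure gives no mass to proper subvarieties.
\end{fact}

\subsection{An approximation of $L$ by $\Delta_j$}
Let $\|\cdot\|$ denote the Euclidean norm of the coefficients of a complex
polynomial.

\begin{lemma}\label{th:approximation}
Locally uniformly on $\{\Res F\neq 0\}$,
\begin{gather*}
 \lim_{j\to\infty}\frac{\log\|\Delta_j(F)\|}{d^{j(N+1)}}=L(f)+\log d.
\end{gather*}
\end{lemma}

\begin{proof}
The measure $\nu:=(\rd\rd^c\log^+\|\cdot\|_\infty)^{N+1}$ is the Haar probability
measure on the unit torus, and $(F^j)^*\nu=d^{j(N+1)}(\rd\rd^cg_{F,j})^{N+1}$.
Hence
\begin{gather*}
 \frac{1}{d^{j(N+1)}}\int\log|\Delta_j(F)|\,\rd\nu
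 =\int\log|J_F|\,(\rd\rd^cg_{F,j})^{N+1}.
\end{gather*}
The integral on the left is a logarithmic Mahler measure, so it differs from
$\log\|\Delta_j(F)\|$ by $O(\deg\Delta_j(F))=O(d^{jN})$.

The currents $\rd\rd^cg_{F,j}$ and $\rd\rd^cg_F$ extend to $\bP^{N+1}$ with mass
one and with continuous local potentials. On $\bP^{N+1}$, the current
$\rd\rd^c\log|J_F|$ is the difference of two effective divisors of degree
$\deg J_F$. Integrating by parts, we see that the right hand side differs from
$L(f)+\log d$ by at most $2(N+1)(\deg J_F)\sup|g_{F,j}-g_F|$. Fact
\ref{th:Lyapunov} now gives the assertion.
\end{proof}

\subsection{A lower bound for $\eta_m$}
A {\itshape frame} is a set of $N+2$ points of $\bP^N$ no $N+1$ of which lie in a
hyperplane. The {\itshape standard frame} consists of the coordinate points and
$(1:\cdots:1)$.

\begin{lemma}\label{th:height}
Let $Y$ be admissible. There are constants $\kappa,C>0$ and, for each $m\in\bN$,
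a closed subset $Z_m\subsetneq Y$ with the following property. Let $f$ be an
algebraic family which lies in $Y$ but not in $Z_m$, and for which the points of
the standard frame are preperiodic. Then for every movable class $\alpha$,
\begin{gather}
 h(f)\le C\,h_{\cM}(f)\quad\text{and}\quad
 \eta_m(f)\ge(\kappa m-C)\,h_{\cM}(f).\label{eq:height}
\end{gather}
\end{lemma}

\begin{proof}
Choose $V$ as in Fact \ref{th:measure}, for example inside a general linear
section of the preimage of $Y$ in $\End$. Set $q=\dim V$ and
$a_j=d^{j(N+1)}$. The coefficients of $\Delta_j$ define a morphism $\phi_j$ from
$\End$ to a projective space. With $G=F^j$ and an extra variable $t$, Poisson's
formula for resultants (\cite[Chapter 3, \S 3]{CLO}) reads
\begin{gather*}
 (\Res G)^{\deg J_F}\Delta_j(F)(\tilde y)
 =\pm\Res\bigl(G_0-\tilde y_0t^{d^j},\ldots,G_N-\tilde y_Nt^{d^j},J_F\bigr).
\end{gather*}
The resultant on the right has degree $d^{jN}\deg J_F$ in each of its first $N+1$
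arguments and degree $a_j$ in the last one. The coefficients of $G$ and of $J_F$
have degrees $(d^j-1)/(d-1)$ and $N+1$ in those of $F$. So $\phi_j$ is given by
forms of degree at most $C_1a_j$ in the coefficients of $F$, where
$C_1=(N+1)(N+2)$.

Take a smooth projective compactification $V_j$ of $V$ on which the coefficient
embedding, the map to $\bP^r$ given by $\sigma$, and $\phi_j$ are morphisms. Let
$I$, $A$, and $H_j$ be the respective pullbacks of $\cO(1)$. They are nef, $A$ is
big, and $C_1a_jI-H_j$ is linearly equivalent to an effective divisor. Hence
\begin{gather*}
 H_j^{q-1}\cdot A\le(C_1a_j)^{q-1}(I^{q-1}\cdot A),
\end{gather*}
and $I^{q-1}\cdot A$ does not depend on $j$. On the other hand,
$H_j^q=\int_V(\phi_j^*\omega_{\mathrm{FS}})^q$. By Lemma \ref{th:approximation},
local potentials of $\phi_j^*\omega_{\mathrm{FS}}/a_j$ converge locally uniformly
to $L+\log d$, so the $q$-th powers of these forms converge weakly to
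$(T_{\bif}|V)^q$. By Fact \ref{th:measure},
\begin{gather*}
 \liminf_{j\to\infty}H_j^q/a_j^q>0.
\end{gather*}
Siu's inequality (\cite[Theorem 2.2.15]{Lazarsfeld}) says that for nef
$\bQ$-divisors $H$ and $H'$, the class $H-H'$ is big if
$H^q>qH^{q-1}\cdot H'$. Therefore there are a rational $\kappa>0$ and
$j_0\in\bN$ such that $H_j-\kappa a_jA$ is big on $V_j$ for every $j>j_0$. Also,
$C_2A-I$ is big on $V_1$ for some $C_2\in\bN$.

Represent $C_2A-I$ and the classes $H_j-\kappa a_jA$, $j_0<j\le m$, by effective
$\bQ$-divisors, and let $U_m\subset V$ be the complement of their supports.
Choose a closed $Z_m\subsetneq Y$ such that the image of $U_m$ contains
$Y\setminus Z_m$.

Let $f$ be as in the statement. Over a finite extension $K'$ of $K$, we can write
$f=\gamma^{-1}\circ f'\circ\gamma$, where $f'\in U_m(K')$ and
$\gamma\in\PGL_{N+1}(K')$. Let $F'$ be a lift of $f'$. The above divisors pull
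back under the rational map defined by $f'$ to effective divisors, and these have
non-negative degree on a movable class. Thus $h(f')\le C_2h_{\cM}(f)$, and
$h(\Delta_j(F'))\ge\kappa a_jh_{\cM}(f)$ for $j_0<j\le m$. In particular,
\begin{gather*}
 \eta_m(f')\ge\kappa(m-j_0)\,h_{\cM}(f).
\end{gather*}

It remains to pass from $f'$ to $f$. The map $\gamma$ sends the standard frame to
a frame of preperiodic points of $f'$, and its entries are universal
multihomogeneous polynomials in the coordinates of these points. By
\eqref{eq:preperiodic}, the heights of $\gamma$, $\gamma^{-1}$, and $f$ are
therefore at most $C_3h(f')$, where $C_3$ depends only on $N$ and $d$. Up to a
scalar, $\Delta_j(F')=\Delta_j(F)\circ\gamma^{-1}$, so that
\begin{gather*}
 h(\Delta_j(F'))\le h(\Delta_j(F))+(N+1)(d-1)d^{jN}h(\gamma^{-1}).
\end{gather*}
Dividing by $a_j$ and summing, we get
$\eta_m(f)\ge\eta_m(f')-(N+1)h(\gamma^{-1})$. This proves \eqref{eq:height} with
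$C=\kappa j_0+(N+1)C_2C_3$.
\end{proof}

\section{On invariant differential equations}\label{sec:invariant}

In this section, $K$ is an arbitrary field of characteristic $0$.

\subsection{Generic endomorphisms}
We call $f\in\End(K)$ {\itshape generic} if $[f]$ lies in no proper closed subset
of $\cM$ defined over $\bQ$. In this case, after extending $K$ and conjugating
$f$ by a matrix with independent transcendental entries, we may assume that $f$
itself lies in no proper closed subset of $\End$ defined over $\bQ$.

\begin{fact}[{Fakhruddin \cite{Fakhruddin}}]\label{th:Fakhruddin}
Over an algebraically closed field of characteristic $0$, the only irreducible
preperiodic subvarieties of a generic endomorphism of $\bP^N$ of degree $d>1$ are
points and $\bP^N$.
\end{fact}

For integers $k\ge 1$ and $1\le t\le N-1$, let $\cE_{t,k}$ be the vector bundle
on $\bP^N$ whose fiber at $z$ consists of those polynomial functions of
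$(\xi_1,\ldots,\xi_t)\in(T_z\bP^N)^t$ which are forms of degree $k$ in
$\xi_1\wedge\cdots\wedge\xi_t$. A rational section $\omega$ has the pullback
\begin{gather*}
 (f^*\omega)_z(\xi_1,\ldots,\xi_t):=\omega_{f(z)}(Df\,\xi_1,\ldots,Df\,\xi_t).
\end{gather*}

\begin{lemma}\label{th:tensor}
Let $N\ge 2$ and let $f$ be generic. There is no non-zero rational section
$\omega$ of $\cE_{t,k}$ such that $f^*\omega$ is the product of $\omega$ and a
rational function.
\end{lemma}

\begin{proof}
We may assume that $K$ is algebraically closed and that $f$ lies in no proper
closed subset of $\End$ defined over $\bQ$.

We first note that $J_F$ is irreducible. For each $x\neq 0$, the linear map
$F\mapsto DF(x)$ is onto the space of matrices. So for a general $F$, the map
$x\mapsto DF(x)$ is transverse on $\{x\neq0\}$ to the strata of matrices of given
rank. The hypersurface $\{J_F=0\}$ is then singular only where $DF$ has corank at
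least two, which happens in codimension at least four. A reducible or non-reduced
hypersurface in $\bP^N$ has a non-empty singular locus of codimension at most two
in $\bP^N$.

Suppose that $\omega$ exists. Multiplying it by a quotient of forms, we may view
it as a regular section of $\cE_{t,k}\otimes\cO(e)$ which vanishes along no
hypersurface. Then $F^*\omega=P\omega$ for a non-zero form $P$ of degree
$(d-1)e$. Away from the critical locus, $F^*\omega$ vanishes only on
$f^{-1}(\{\omega=0\})$, which has codimension at least two. Hence $P$ is a
constant multiple of $J_F^a$ for some integer $a\ge 0$, and
\begin{gather}
 e=(N+1)a.\label{eq:twist}
\end{gather}

Consider the set of maps in $\End$ for which there is a non-zero
$\omega\in H^0(\bP^N,\cE_{t,k}\otimes\cO(e))$ such that $F^*\omega$ and
$J_F^a\omega$ are linearly dependent. Since $\omega$ ranges over a projective
space, this set is closed, and it is defined over $\bQ$. So it is all of $\End$,
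and we may replace $f$ by the complex map
\begin{gather*}
 f(z):=(z_1^d+1,\ldots,z_N^d+1).
\end{gather*}

In the affine chart, write $\omega=\sum_I\varphi_I(z)\xi^I$. Here the
$\varphi_I$ are polynomials, and $\xi^I$ ranges over the monomials of total
degree $kt$ in the coordinates of $\xi_1,\ldots,\xi_t$. Fix $I$ with
$\varphi_I\neq 0$, and let $k_i$ be the total degree of $\xi^I$ in the $i$-th
coordinates of these vectors. Since $Df$ is diagonal,
\begin{gather}
 \varphi_I(f(z))=C\,\varphi_I(z)\prod_{i=1}^Nz_i^{(d-1)(a-k_i)}
 \quad\text{for some }C\in\bC^*.\label{eq:functional}
\end{gather}
Comparing degrees in $z_i$, we get $a-k_i=\deg_{z_i}\varphi_I\ge 0$. In
particular, $f$ maps the zero set of $\varphi_I$ into itself. If $a>k_i$, then by
\eqref{eq:functional} this zero set contains $\{z_i=1\}$, and hence the
infinitely many hyperplanes $z_i=1,2,2^d+1,\ldots$, which is absurd. Thus all the
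$\varphi_I$ are constant, and $kt=\sum_ik_i=Na$.

Near the hyperplane at infinity, use the coordinates $(s,\zeta_2,\ldots,\zeta_N)$
given by $z=\zeta/s$, where $\zeta=(1,\zeta_2,\ldots,\zeta_N)$. Evaluate $\omega$
on $\partial/\partial s$ and $t-1$ constant combinations of the
$\partial/\partial\zeta_i$. In the coordinates $z$, these vectors are
$-\zeta/s^2$ and $v_2/s,\ldots,v_t/s$, where the $v_i$ are arbitrary vectors whose
first coordinate is $0$. The value is
\begin{gather*}
 \pm s^{-k(t+1)}\,\omega(\zeta,v_2,\ldots,v_t).
\end{gather*}
A general $t$-plane has a basis of the form $\zeta,v_2,\ldots,v_t$, so this value
is not identically zero. But the pole of $\omega$ at infinity has order at most
$e$. By \eqref{eq:twist}, we obtain $k(t+1)\le(N+1)kt/N$, that is, $t\ge N$. This
is a contradiction.
\end{proof}

\subsection{Trivial deformations}
Let $\partial$ be a derivation of $K$. Differentiating the coefficients of
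$f\in\End(K)$ gives a regular section $f^\partial$ of $f^*T\bP^N$, that is, a
tangent vector of $\End$ at $f$. We say that $f^\partial$ is {\itshape trivial} if
it is tangent to the conjugacy class of $f$, which means that
\begin{gather}
 f^\partial=v\circ f-Df\cdot v\label{eq:trivial}
\end{gather}
for some regular vector field $v$ on $\bP^N$. This is a finite system of linear
equations for $v$, so it is solvable over $K$ if it is solvable over an extension
of $K$.

\begin{lemma}\label{th:rigidity}
Suppose that $N=1$ or that $f$ is generic. Let $S\subset\bP^N(K)$ be a Zariski
dense set satisfying $f(S)\subset S$. If there is a non-zero polynomial $R$ such
that $R(z,\partial z)=0$ for all $z\in S\cap K^N$, then $f^\partial$ is trivial.
\end{lemma}

\begin{proof}
Let $\Gamma\subset\bA^{2N}$ be the Zariski closure, over $\overline K$, of
$\{(z,\partial z):z\in S\cap K^N\}$. It dominates the first factor $\bA^N$ and is
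a proper subset, so its general fiber $\Gamma_z$ has some dimension $s$ with
$0\le s\le N-1$. Since $f(S)\subset S$, the map
\begin{gather*}
 (z,w)\mapsto(f(z),\theta_z(w)),\qquad\theta_z(w):=Df(z)w+f^\partial(z),
\end{gather*}
sends $\Gamma\cap\{F_0(1,z)\neq 0\}$ into $\Gamma$. Let $\Gamma_z'$ be the union
of the $s$-dimensional components of $\Gamma_z$. For a general $z$, the affine map
$\theta_z$ is invertible, and $\Gamma_z'$ and $\Gamma_{f(z)}'$ have the same
degree. Hence
\begin{gather}
 \theta_z(\Gamma_z')=\Gamma_{f(z)}'\quad\text{for a general }z.
 \label{eq:invariant}
\end{gather}

Suppose that $s\ge 1$, so that $N\ge 2$. The points at infinity of $\Gamma_z'$
form a closed subset of $\bP(T_z\bP^N)$ of pure dimension $s-1$, and by
\eqref{eq:invariant}, $Df(z)$ maps it onto the corresponding set at $f(z)$. Its
Chow form depends rationally on $z$, and defines a non-zero rational section
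$\omega$ of $\cE_{N-s,k}$ for some $k\ge 1$. The sections $f^*\omega$ and
$\omega$ are proportional at a general point, which contradicts Lemma
\ref{th:tensor}.

Therefore $s=0$. The barycenter $v(z)$ of the finite set $\Gamma_z'$ is a
rational vector field on $\bP^N$, and satisfies \eqref{eq:trivial} by
\eqref{eq:invariant}. Let $B$ be its polar divisor. As $f$ is finite, the polar
divisor of $v\circ f$ is $f^*B$. As $Df$ and $f^\partial$ are regular,
\eqref{eq:trivial} gives $f^*B\le B$. Since $\deg f^*B=d\deg B$, we have $B=0$,
so $v$ is regular.
\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{sec:proof}

\subsection{Basic facts on ultraproducts}
Fix a non-principal ultrafilter on $\bN$, and say that a property holds for
{\itshape almost all} $i$ if it holds on a member of the ultrafilter. The
ultraproduct $K_\infty$ of fields $K_i\supset\bC$ is the field of sequences
$(t_i)$, $t_i\in K_i$, modulo equality for almost all $i$. Derivations, subsets of
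$\bP^N(K_i)$, endomorphisms of degree $d$, and non-zero polynomials of bounded
degree over the $K_i$ define objects of the same kind over $K_\infty$. A finite
system of polynomial equations and inequations holds over $K_\infty$ if and only
if it holds for almost all $i$.

If $N\ge 2$, let $W_1\subset W_2\subset\cdots$ be proper closed subsets of $\cM$
such that every proper closed subset defined over $\bQ$ is contained in one of
them. If $N=1$, set $W_i=\emptyset$ for all $i$.

\begin{lemma}\label{th:limit}
For all large $i$, let $f_i\in\End(K_i)$ and $S_i\subset\bP^N(K_i)$ satisfy
\begin{gather}
 [f_i]\notin W_i,\quad f_i(S_i)\subset S_i,\quad\text{and}\quad\#S_i\ge i.
 \label{eq:sequence}
\end{gather}
Then $S_\infty$ is invariant under $f_\infty$ and Zariski dense, and $f_\infty$ is
generic if $N\ge 2$. Moreover, there is $n_1\in\bN$, depending only on $N$, $d$,
and $(W_i)$, such that for $i\ge n_1$ the conditions \eqref{eq:sequence} imply
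that $S_i$ contains a frame.
\end{lemma}

\begin{proof}
The set $S_\infty$ is infinite and invariant, so it is dense if $N=1$. If
$N\ge 2$, then $[f_\infty]$ lies in no $W_i$, so $f_\infty$ is generic. The finite
map $f_\infty$ acts on the finite set of top dimensional components of the closure
of $S_\infty$. These components are thus preperiodic and of positive dimension,
and the density follows from Fact \ref{th:Fakhruddin}.

The conditions \eqref{eq:sequence} become stronger as $i$ increases. So if the
last assertion failed, we could choose the sequence so that no $S_i$ contains a
frame. But the dense set $S_\infty$ contains a frame, and hence so does $S_i$ for
almost all $i$.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}
Fix $\beta>0$. We prove \eqref{eq:main} first, and then treat the Latt\`es
families. Note that \eqref{eq:main} implies that $K_X$ is big, because the sum of
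a big class and a pseudoeffective class is big.

\begin{proof}[Proof of \eqref{eq:main}]
We begin with a statement for a single admissible variety.

\begin{claim}
For every admissible $Y$, there are $n\in\bN$ and a closed subset
$Z\subsetneq Y$ such that \eqref{eq:main} holds for every family of maximal
variation which lies in $Y$, does not lie in $Z$, and has at least $n$ marked
preperiodic points.
\end{claim}

\begin{proof}
Take $\kappa$ and $C$ from Lemma \ref{th:height}, and fix $m\in\bN$ so large that
\begin{gather}
 \kappa m-C>4^{N+1}(N+2)(\beta+\dim\cM+1+4\rho C).\label{eq:choice}
\end{gather}
Suppose that the claim is false. Then for every $i\ge n_1$, there is a
counterexample $f_i$ over some $X_i$ for $n=i$ and $Z=Z_m\cup W_i$. Let $S_i$ be
the set of all its marked preperiodic points, and set $K_i=\bC(X_i)$. By Lemma
\ref{th:limit}, after a conjugation over $K_i$ we may assume that $S_i$ contains
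the standard frame.

Lemma \ref{th:derivation} provides a movable class on $X_i$ with
$h_{\cM}(f_i)>0$ and a derivation $\partial_i\neq 0$. By \eqref{eq:small},
\eqref{eq:height}, and \eqref{eq:choice}, the inequality \eqref{eq:large} holds
for $f_i$. So Lemma \ref{th:equation} gives a non-zero polynomial $R_i$, of degree
bounded independently of $i$, such that $R_i(z,\partial_iz)=0$ on $S_i\cap K_i^N$.

In the ultraproduct, the non-zero polynomial $R_\infty$ satisfies
$R_\infty(z,\partial_\infty z)=0$ on $S_\infty\cap K_\infty^N$. By Lemmas
\ref{th:limit} and \ref{th:rigidity}, $f_\infty^{\partial_\infty}$ is trivial.
Hence $f_i^{\partial_i}$ is trivial for almost all $i$. The coordinates of
$\sigma$ are conjugation invariant functions on $\End$ with complex coefficients,
so for such an $i$, the derivation $\partial_i$ annihilates the coordinates of
$\sigma([f_i])$. Since $f_i$ has maximal variation, $K_i$ is algebraic over the
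field which these coordinates generate over $\bC$. Thus $\partial_i=0$, a
contradiction.
\end{proof}

For $N\ge 2$, the claim for $Y=\cM$ is what we want. For $N=1$, we show by
Noetherian induction that for every closed $Y\subset\cM$ there is $n(Y)$ such
that \eqref{eq:main} holds for all families of maximal variation which lie in $Y$
but not in $\cL$ and have at least $n(Y)$ marked preperiodic points. We may assume
that $Y$ is irreducible. If $Y$ is a point or $Y\subset\cL$, there is no such
family. Otherwise $Y$ is admissible, and we set $n(Y):=\max\{n,n(Z)\}$ with $n$
and $Z$ as in the claim. The case $Y=\cM$ finishes the proof.
\end{proof}

\begin{proof}[Proof for Latt\`es families]
Let $N=1$, and let $f$ have maximal variation and lie in $\cL$. Then $X$ is a
curve. Over an extension $K'$ of $K=\bC(X)$ of degree at most $24$, the four
postcritical points of $f$ are rational. Take a double cover of $\bP^1$ over $K'$
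branched at them, with one ramification point as the origin. This is an elliptic
curve with non-constant $j$-invariant. The map $f$ is induced by $p\mapsto ap+p_0$,
where $a$ is an integer with $a^2=d$ and $2p_0=0$ (see \cite{MilnorLattes}). So
the preperiodic points of $f$ are images of torsion points.

There are at most $\ell^3$ torsion points of order at most $\ell$. If $f$ has $n$
marked preperiodic points, then one of them lifts to a point of some order
$\ell\ge n^{1/3}$, defined over an extension of $K$ of degree at most $48$. A
cover of $X$ of degree at most $48$ thus dominates the modular curve $X_1(\ell)$,
so the gonality of $X_1(\ell)$ is at most $48$ times that of $X$. The gonality of
$X_1(\ell)$ tends to $\infty$ with $\ell$ (Abramovich \cite{Abramovich}). For $n$
larger than an absolute constant, $X$ therefore has gonality at least three, and
hence genus at least two. Increasing $n_0$ if necessary, we obtain the last
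assertion of Theorem \ref{th:main}.
\end{proof}

\section{Proof of Theorem \ref{th:moduli} and its corollaries}\label{sec:moduli}

Take $n_0$ and $Z$ from Theorem \ref{th:main} for $\beta=1$, and enlarge them so
that $n_0\ge\max\{n_1,3\}$ and $Z\supset W_{n_1}$.

\begin{proof}[Proof of Theorem $\ref{th:moduli}$]
Let $\#\cP\ge n_0$, and let $X_0\subset\cM[\cP]$ be an irreducible subvariety of
positive dimension. If $N\ge 2$, assume that its image in $\cM$ is not contained
in $Z$. By Lemma \ref{th:limit}, some $N+2$ of the marked points form a frame at
some point of $X_0$. On the open subset of $\cM[\cP]$ where they form a frame,
each class has a unique representative for which they are, in a fixed order, the
standard frame. This representative is given by a conjugation invariant morphism
on an open subset of $\End[\cP]$, so it depends algebraically on the class.

We thus get an algebraic family with at least $\#\cP$ marked preperiodic points
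over a smooth projective model $X$ of $X_0$. An endomorphism has only finitely
many points of a given preperiod and period, so $\cM[\cP]\to\cM$ has finite
fibers, and the family has maximal variation. Theorem \ref{th:main} shows that $X$
is of general type. This proves the second and third assertions.

Finally, $\End[\cP]$ is locally defined in $\End\times(\bP^N)^{\cP}$ by
$N\cdot\#\cP$ equations, so each of its components has dimension at least
$\dim\End$. The projection to $\End$ has finite fibers, so each component
dominates $\End$. Hence each component of $\cM[\cP]$ dominates $\cM$, and the
first assertion follows from the second.
\end{proof}

\begin{proof}[Proof of Corollary $\ref{th:superattracting}$]
The restriction of $f$ to such a subvariety has maximal variation, and the orbit
of $c$ consists of $n$ marked preperiodic points. So Theorem \ref{th:main} applies
to a smooth projective model of the subvariety.
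\end{proof}

\begin{proof}[Proof of Corollary $\ref{th:Lang}$]
Let $\#\cP\ge n_0$. Placing three marked points at $0,1,\infty$ identifies
$\cM_d^1[\cP]$ over $\bQ$ with a subvariety of $\End[\cP]$. Each geometric
component of the Zariski closure of $\cM_d^1[\cP](k)$ has a dense set of
$k$-points. By Theorem \ref{th:moduli} and the Bombieri--Lang conjecture, it is a
point. So only finitely many $\PGL_2(k)$-conjugacy classes of $f$ realize $\cP$ in
$\bP^1(k)$, and the first assertion follows.

Suppose that $f$ has at least $n_0$ preperiodic points in $\bP^1(k)$ of eventual
period at most $\ell$. Starting from the empty set and adding one cycle or one
preimage at a time, we find an invariant subset whose cardinality is between $n_0$
and $n_0+\ell$. There are finitely many portraits of these sizes, so $f$ belongs
to one of finitely many $\PGL_2(k)$-conjugacy classes. By Northcott's theorem,
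each of these has finitely many preperiodic points in $\bP^1(k)$, which proves the
second assertion.
\end{proof}

\end{document}
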